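\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Leb}{\mathrm{Leb}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\block}[4]{\begin{bmatrix}\mathtt{#1}&\mathtt{#2}\\ \mathtt{#3}&\mathtt{#4}\end{bmatrix}}

\title{Band spectrum in substitution systems}
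\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe, at every coupling, the spectrum of Schr\"odinger operators generated by a class of primitive substitutions on $\Z^d$, $d\ge2$, which includes the non-separable period doubling substitution. In one dimension such spectra are Cantor sets of measure zero. Here the spectrum is the closure of its interior, and almost every energy with respect to the density of states is an interior point and carries an exact Bloch wave. For blocks of side $L\ge3$, the boundary of the spectrum has dimension at most $\log2/\log L$, and the Lebesgue measures of the spectra of the periodic approximations converge exponentially fast. For weakly coupled period doubling in $d\ge3$, the spectrum is a single interval. The spectrum of the chair tiling is also the closure of its interior whenever two opposite letters have the same potential.
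\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{Sec:Intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Two block substitutions guide this work: the higher-dimensional period doubling substitution and the chair tiling. Their Schr\"odinger operators do not split into one-dimensional factors, and we ask what their spectra look like. On $\Z$, the spectrum for an aperiodic potential generated by a primitive substitution is always a Cantor set of Lebesgue measure zero \cite{Len02,LTWW02}. On $\Z^d$ it is usually approached through periodic approximations. Band, Beckus, Pogorzelski and Tenenbaum \cite{BBPT26} showed that the limit of such approximations, and even its Lebesgue measure, can depend on the initial configuration. Their results compare this limit with the spectrum of the substitution system, but leave the latter undetermined. Even in the absence of such spectral pollution, convergence of the spectra does not imply convergence of their measures, see the discussion in \cite{Bec26}.

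We determine the structure of the spectrum for two classes of substitutions and for arbitrary values of the potential. It consists of intervals and their accumulation points.

Throughout, $d\ge2$ and $L\ge2$ are integers, $\Aa$ is a finite alphabet and $F:=\{0,\dots,L-1\}^d$. A rule $S_0:\Aa\to\Aa^F$ defines the \emph{block substitution}
\[
S(\omega)(f+Ly):=S_0(\omega(y))(f),\qquad f\in F,
\]
which acts on configurations $\omega\in\Aa^{\Z^d}$ and on finite patches. It is \emph{primitive} if, for some $n$, all letters occur in each of the patches $S^n(a)$, $a\in\Aa$. The subshift $\Omega(S)$ is the set of configurations all of whose finite patches occur in some $S^n(a)$.

For bounded $V:\Z^d\to\R$ let $H_V:=\Delta+V$ on $\ell^2(\Z^d)$, where $(\Delta\psi)(x):=\sum_{y\sim x}\psi(y)$ is the sum over nearest neighbors. Given $v:\Aa\to\R$, we write $H_\omega:=H_{v\circ\omega}$. If $S$ is primitive, then the spectrum $\Sigma:=\sigma(H_\omega)$ and the integrated density of states $\Nn:\R\to[0,1]$ are the same for all $\omega\in\Omega(S)$. A function on $\Z^d$ is \emph{$q$-periodic} if it is invariant under $q\Z^d$. A \emph{Bloch wave} of energy $E$ is a solution of $H_V\psi=E\psi$ of the form
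\[
\psi(x)=e^{ik\cdot x}u(x),\qquad k\in\R^d,\quad u\neq0\text{ $q$-periodic for some }q .
\]

\subsection{Period doubling}\label{Subsec:PD}
Let $\Aa=\{\mathtt0,\mathtt1\}$. The period doubling rule maps $\mathtt1$ to a block of zeros, and $\mathtt0$ to a block of zeros with a single $\mathtt1$ at the origin. For $d=L=2$ it reads
\[
\mathtt0\mapsto\block0010,\qquad \mathtt1\mapsto\block0000 .
\]
This substitution is primitive. Put $\nu(x):=\sup\{n\mid x\in L^n\Z^d\}$. Then $\Omega(S)$ contains a configuration whose letter at $x\ne0$ is the parity of $\nu(x)$. It has no period $t\neq0$, since $\nu(x)=\nu(t)+1$ implies $\nu(x+t)=\nu(t)$. If $v(\mathtt0)\ne v(\mathtt1)$, the potential is not a sum of functions of the single coordinates, because in each coordinate direction it is constant along some line.

The patches $S^n(\mathtt0)$ and $S^n(\mathtt1)$ differ at exactly one site. Each $\omega\in\Omega(S)$ is therefore $L^n$-periodic outside one coset of $L^n\Z^d$, called the \emph{hole}. Suppose that a periodic approximation has two independent Bloch waves with the same energy and the same Floquet multipliers on $L^n\Z^d$. Then a linear combination of them vanishes on the hole, and so it also solves the aperiodic equation.

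Our main result, Theorem~\ref{Thm:Main}, says that this coincidence occurs at almost every energy. For every $v$,
\[
\Sigma=\overline{\operatorname{int}\Sigma}\qquad\text{and}\qquad d\Nn(\operatorname{int}\Sigma)=1 .
\]
One interval of $\Sigma$ alone carries at least two thirds of the states, see Remark~\ref{Rem:TwoThirds}. The labels of the open gaps lie in a compact set of dimension at most $\log2/(d\log L)$, although the gap labelling theorem permits a dense set of labels. Furthermore,
\[
\dim_H\partial\Sigma\le\frac{\log2}{\log L}
\qquad\text{and}\qquad
\Leb\bigl(\sigma(H_{S^n(\omega_0)})\,\triangle\,\Sigma\bigr)\le C\Bigl(\frac2L\Bigr)^n
\]
for every initial configuration $\omega_0$, with $C$ independent of $v$ and $\omega_0$. These two estimates have content when $L\ge3$. Finally, $\Sigma$ is an interval if $d\ge3$ and $v$ is small, see Theorem~\ref{Thm:Weak}.

Theorem~\ref{Thm:Main} uses no symmetry of the rule. It holds for all primitive \emph{pointed} substitutions, see Definition~\ref{Def:Pointed}.

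\subsection{Chair tiling}\label{Subsec:Chair}
In the notation of \cite{BBPT26}, the chair tiling is generated by the primitive rule
\[
\mathtt r\mapsto\block yrrg,\qquad
\mathtt y\mapsto\block ybry,\qquad
\mathtt b\mapsto\block ybbg,\qquad
\mathtt g\mapsto\block gbrg .
\]
Assume that $v(\mathtt y)=v(\mathtt g)=:w$. The potential is still aperiodic and non-separable when $v(\mathtt r)\ne v(\mathtt b)$, see Appendix~\ref{App:Chair}. Its holes are now parallel diagonal lines, and it is symmetric under reflection in them. Bloch waves that are odd under these reflections vanish on the holes. It follows again that $\Sigma$ is the closure of its interior, for all values of the three parameters. Some of the bands are explicit:
\begin{equation}\label{Eq:ChairBands}
\Bigl\{E\in\R\;\Big|\;0\le\bigl((E-w)(E-v(\mathtt r))-4\bigr)\bigl((E-w)(E-v(\mathtt b))-4\bigr)\le16\Bigr\}\subseteq\Sigma ,
\end{equation}
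see Corollary~\ref{Cor:Chair}. The same argument covers all primitive \emph{mirrored} substitutions, see Definition~\ref{Def:Mirrored}. In both examples the Bloch waves also force transport: the $p$-th moment of the position grows at least like $t^{p-1}$, see Corollary~\ref{Cor:Transport}.

\subsection{Summary and outlook}
To our knowledge, intervals in the spectrum of an aperiodic primitive substitution system were known only for models built from one-dimensional factors. Examples are the weakly coupled square Fibonacci Hamiltonian \cite{DG11} and the labyrinth model \cite{Tak16}. Results of Bethe--Sommerfeld type for limit-periodic potentials, such as \cite{KL13}, require uniform approximation by periodic potentials. A finitely valued aperiodic potential admits no such approximation.

Solutions that vanish on the support of a perturbation are a known device. They occur for the free Laplacian with one point interaction per cell \cite{GHM80}. For trimmed random operators, odd reflection was used by Elgart and Sodin \cite{ES17}, extended states in wave guides were found by Kirsch and Krishna \cite{KK20}, and transport bounds were derived from such solutions by Hislop, Kirsch and Krishna \cite{HKK24}. Sections~\ref{Subsec:Mirror} and~\ref{Subsec:Transport} apply these ideas at all scales of a substitution. For the one-dimensional period doubling substitution, exact extended solutions are known at countably many energies, see \cite{BG95}.

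The main new step is in Section~\ref{Sec:Labels}. The band functions of the approximations are unknown, and consecutive approximations are not close in norm. We control them by a topological argument. If a Fermi surface misses its translates, then its planar sections contain only contractible loops, by a version of the universal chord theorem, cf.\ \cite{Hop37}. This attaches an integer label to the energy at each level. Each label has at most two successors, while each band splits into $L^d$ bands. Hence very few bands can end at a gap.

Section~\ref{Sec:Spectral} contains the spectral results. In Section~\ref{Sec:Classes} we verify their hypotheses for pointed and mirrored substitutions.

We do not determine the spectral type. We also leave open whether $\Leb(\partial\Sigma)=0$ for $L=2$. The table tiling, and the chair tiling with four distinct values of $v$, have holes along two transversal families of lines and are not covered.

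%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Spectral results}\label{Sec:Spectral}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first recall some Floquet--Bloch theory. Let $V$ be $q$-periodic and $k\in\R^d$. The fiber $H_V(k)$ is the restriction of $\Delta+V$ to the $q^d$-dimensional space of functions with $\psi(x+qy)=e^{iqk\cdot y}\psi(x)$ for all $x,y\in\Z^d$. It depends only on $k$ modulo $\frac{2\pi}q\Z^d$, and it is unitarily equivalent to
\begin{equation}\label{Eq:Fiber}
\sum_{i=1}^d\bigl(e^{\mathrm ik_i}T_i+e^{-\mathrm ik_i}T_i^*\bigr)+V\quad\text{on }\ell^2\bigl((\Z/q\Z)^d\bigr),\qquad (T_iu)(x):=u(x+e_i).
\end{equation}
The range of its $g$-th smallest eigenvalue is the $g$-th \emph{band}. Let $M(k,E)$ be the number of eigenvalues below $E$. The integrated density of states $\Nn_V(E)$ is the mean of $q^{-d}M(k,E)$ over $k$. We use three facts.
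\begin{enumerate}[(F1)]
\item Each band has length at most $2\pi d/q$, because \eqref{Eq:Fiber} is $2$-Lipschitz in each $k_i$.
\item $|M(k,E)-q^d\Nn_V(E)|\le dq^{d-1}$, because all fibers have the same compression to $\{1,\dots,q-1\}^d$.
\item For fixed $E,k_2,\dots,k_d$, the trigonometric polynomial $k_1\mapsto\det(H_V(k)-E)$ is not zero, because its top coefficient is $\det T_1=\pm1$.
\end{enumerate}

A bounded potential $V$ is \emph{regular Toeplitz} if there are periodic sets $W_n$, decreasing to the empty set and with densities tending to zero, such that $V$ agrees off $W_n$ with a periodic potential $V_n$. The next statements are standard.

\begin{proposition}\label{Prop:Standard}
Let $V:\Z^d\to\R$ be bounded.
\begin{enumerate}[(a)]
\item If $H_V\psi=E\psi$ has a bounded solution $\psi\ne0$, then $E\in\sigma(H_V)$.
\item For $E\in\sigma(H_V)$ and $R\in\N$, there is a $\varphi\ne0$ supported in a cube of side $R$ with $\|(H_V-E)\varphi\|\le C_dR^{-1}\|\varphi\|$.
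\item If $V$ is regular Toeplitz, then $\Nn_{V_n}$ converges uniformly to the integrated density of states $\Nn_V$. This function is continuous and $\supp d\Nn_V=\sigma(H_V)$. In particular, $\sigma(H_V)$ has no isolated points.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), truncate $\psi$ to large cubes. For (b), let $\chi$ be a product of tent functions supported in a cube of side $R$, with translates $\chi_y$. Then
\[
\sum_y\|\chi_y\psi\|^2=\|\chi\|^2\|\psi\|^2,\qquad \sum_y\|[\Delta,\chi_y]\psi\|^2\le CR^{-2}\|\chi\|^2\|\psi\|^2 .
\]
If $\psi$ is a sufficiently good approximate eigenfunction, some $\varphi=\chi_y\psi$ is as required, cf.\ \cite{BT25}. In (c), the rank inequality bounds $|\Nn_V-\Nn_{V_n}|$ by the density of $W_n$, and $\Nn_{V_n}$ is continuous by (F3). The measure $d\Nn_V$ is a limit of averages of spectral measures of $H_V$, so it lives on $\sigma(H_V)$. It charges every neighborhood of a point of $\sigma(H_V)$, because the approximate eigenfunctions from (b) recur periodically.
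\end{proof}

\subsection{Point holes}\label{Subsec:Point}
For $f\in F$, define the \emph{column map} $\pi_f:\Aa\to\Aa$ by $\pi_f(a):=S_0(a)(f)$.

\begin{definition}\label{Def:Pointed}
A block substitution is \emph{pointed}, of depth $j\in\N_0$, if there is an $f_*\in F$ such that $\pi_f$ is constant for every $f\ne f_*$, and $\pi_{f_*}^j\circ\pi_f$ is the same map for all $f\ne f_*$.
\end{definition}

The period doubling substitution is pointed of depth $0$.

\begin{theorem}\label{Thm:Main}
Let $S$ be a primitive pointed substitution and let $v:\Aa\to\R$ be arbitrary. There are sets $\Cc_0\subseteq\Cc_1\subseteq\dots\subseteq\Sigma$, each a finite union of compact intervals and points, whose union $\Cc$ has the following properties.
\begin{enumerate}[(a)]
\item For every $E\in\Cc$ and every $\omega\in\Omega(S)$, the operator $H_\omega$ has a Bloch wave of energy $E$.
\item The set $\Nn(\R\setminus\Cc)$, which contains all gap labels, has upper box dimension at most $\log2/(d\log L)$.
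\item We have $d\Nn(\operatorname{int}\Cc)=1$, and $\Sigma$ is the closure of its interior.
\item The upper box dimension of $\Sigma\setminus\Cc$ and the Hausdorff dimension of $\partial\Sigma$ are at most $\log2/\log L$.
\item There is a constant $C$, depending only on $S$, such that
\[
\Leb\bigl(\sigma(H_{S^n(\omega_0)})\,\triangle\,\Sigma\bigr)\le C(2/L)^n\qquad\text{for all }n\in\N,\ \omega_0\in\Aa^{\Z^d}.
\]
\end{enumerate}
\end{theorem}

The proof uses the following structure of the potential.

\begin{definition}\label{Def:PointHoles}
Let $q_0\in\N$ and $q_m:=q_0L^m$. A bounded potential $V$ has \emph{point holes} if there are cosets $W_0\supseteq W_1\supseteq\dots$ of the lattices $q_m\Z^d$ such that $V$ is $q_0$-periodic off $W_0$ and equals a constant $v_m$ on $W_m\setminus W_{m+1}$.
\end{definition}

For such $V$, let $V_m$ equal $V$ off $W_m$ and $v_m$ on $W_m$. Then $V_m$ is $q_m$-periodic and
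\begin{equation}\label{Eq:Vm}
V=V_m\ \text{ off }W_{m+1},\qquad V_{m+1}=V_m+(v_{m+1}-v_m)\mathbf 1_{W_{m+1}} .
\end{equation}
Write $H_m:=H_{V_m}$, and let $H_m(k)$ and $M_m(k,E)$ refer to the period $q_m$. Set
\[
\Phi_m(E):=\{k\in\R^d\mid E\in\sigma(H_m(k))\},\qquad
\Theta_m:=\tfrac{2\pi}{q_{m+1}}\Z^d\big/\tfrac{2\pi}{q_m}\Z^d .
\]
Thus $\Phi_m(E)$ is the Fermi surface of $H_m$. We call $E$ a \emph{crossing energy of level $m$} if
\[
\Phi_m(E)\cap\bigl(\Phi_m(E)+\theta\bigr)\ne\emptyset\qquad\text{for some }\theta\in\Theta_m\setminus\{0\}.
\]
Let $\Cc_m$ be the set of crossing energies of level at most $m$, and $\Cc:=\bigcup_m\Cc_m$. By the Tarski--Seidenberg theorem $\Cc_m$ is semialgebraic. Being compact, it is a finite union of compact intervals and points. Theorem~\ref{Thm:Main} follows from two lemmas.

\begin{lemma}\label{Lem:Bloch}
Let $V$ have point holes and let $E\in\Cc_m$. If a bounded potential $V'$ agrees with $V$ off $W_{m+1}$, then $H_{V'}$ has a Bloch wave of energy $E$ that vanishes on $W_{m+1}$. In particular, $E\in\sigma(H_{V'})$.
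\end{lemma}

\begin{proof}
The holes are nested, so we may assume that $E$ has level $m$. Then $E$ is an eigenvalue of $H_m(k)$ and of $H_m(k+\theta)$ for some $k$ and some $\theta\ne0$. The two eigenfunctions have different multipliers on $q_m\Z^d$, so they are linearly independent. They have the same multipliers on $q_{m+1}\Z^d$. A nonzero linear combination $\psi$ vanishes at one point of $W_{m+1}$, and hence on all of $W_{m+1}$. By \eqref{Eq:Vm}, $H_{V'}\psi=H_m\psi=E\psi$.
\end{proof}

\begin{lemma}\label{Lem:Few}
Let $V$ have point holes with $\bigcap_mW_m=\emptyset$, and put $s_m:=\operatorname{sign}(v_m-v_{m+1})$.
\begin{enumerate}[(a)]
\item For $E\notin\Cc$, the number $\Nn_V(E)$ belongs to
\[
K:=\Bigl\{\frac{g}{q_0^d}+\sum_{m\ge0}\frac{\varepsilon_m}{q_{m+1}^d}\;\Big|\;g\in\{0,\dots,q_0^d\},\ \varepsilon_m\in\{0,s_m\}\Bigr\}.
\]
\item For $\delta\ge0$, the set $\{E\notin\Cc_m\mid\dist(E,\sigma(H_m))\le\delta\}$ is covered by $(q_0^d+1)2^{m+1}$ intervals of length $2\pi d/q_m+2\delta$.
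\end{enumerate}
\end{lemma}

\begin{proof}
Let $E\notin\Cc_m$. Proposition~\ref{Prop:Labels} provides integers $g_0(E),\dots,g_m(E)$ with
\[
g_{i+1}(E)-L^dg_i(E)\in\{0,s_i\}\quad(i<m),\qquad g_i(E)=M_i(k,E)\ \text{ for some }k\notin\Phi_i(E).
\]
If $E\notin\Cc$, then $g_m(E)/q_m^d\to\Nn_V(E)$ by (F2) and Proposition~\ref{Prop:Standard}~(c). This proves (a).

The recursion also shows that $g_m$ takes at most $(q_0^d+1)2^m$ values on $\R\setminus\Cc_m$. If $g_m(E)=g$, then $E$ lies above the bottom of the $g$-th band of $H_m$ and below the top of the $(g+1)$-st band, as far as these exist. Both endpoints of the bands increase with the index. So one of these two bands realizes $\dist(E,\sigma(H_m))$, and (b) follows from (F1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Let $j$ be the depth of $S$. By Lemma~\ref{Lem:Pointed}, there is an $\omega\in\Omega(S)$ for which $V=v\circ\omega$ has point holes with $q_0=L^j$ and $\bigcap_m W_m=\emptyset$. Define $\Cc_m$ from this $V$. Recall from Lemma~\ref{Lem:Desub} that, for each $n$, every element of $\Omega(S)$ is a translate of some $S^n(\omega_0)$. Lemma~\ref{Lem:Pointed}~(a) and Lemma~\ref{Lem:Bloch} therefore give (a), and also
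\begin{equation}\label{Eq:Common}
\Cc_m\subseteq\Sigma\cap\sigma(H_{S^n(\omega_0)})\qquad\text{for }n=m+j+1\text{ and all }\omega_0 .
\end{equation}

The set $K$ is covered by $(q_0^d+1)2^m$ intervals of length $2q_m^{-d}$, which proves (b). In particular $\Leb(K)=0$. Since $\Nn$ is continuous, it maps $d\Nn$ to Lebesgue measure on $[0,1]$. Hence $d\Nn(\R\setminus\Cc)\le\Leb(K)=0$. The set $\Cc\setminus\operatorname{int}\Cc$ is countable and $d\Nn$ has no atoms, so $d\Nn(\operatorname{int}\Cc)=1$. As $\Sigma=\supp d\Nn$, we obtain (c).

Let $n=m+j+1$ be at least the constant $\kappa$ of Lemma~\ref{Lem:Pointed}. By part (b) of that lemma and Proposition~\ref{Prop:Standard}~(b), both $\Sigma$ and $\sigma(H_{S^n(\omega_0)})$ lie within distance $C_dL^{\kappa-n}$ of $\sigma(H_m)$. By Lemma~\ref{Lem:Few}~(b), the set
\[
\bigl(\Sigma\cup\sigma(H_{S^n(\omega_0)})\bigr)\setminus\Cc_m
\]
is covered by $C2^n$ intervals of length $CL^{-n}$, where $C$ depends only on $S$. This gives (d), because $\partial\Sigma\cap\Cc$ is countable. Together with \eqref{Eq:Common} it gives (e) for $n\ge\kappa$. For $n<\kappa$, note that all these spectra lie in $v(\Aa)+[-2d,2d]$.
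\end{proof}

\begin{remark}\label{Rem:TwoThirds}
For depth $0$ we have $q_0=1$, and $K\subseteq I\cup(I+1)$ for an interval $I\ni0$ of length at most $1/(L^d-1)$. The energies whose $\Nn$-value lies strictly between $I$ and $I+1$ form an interval contained in $\Cc$. Its $d\Nn$-measure is at least $1-1/(L^d-1)\ge2/3$, at every coupling.
\end{remark}

\subsection{Weak coupling}\label{Subsec:Weak}

\begin{theorem}\label{Thm:Weak}
There are $\lambda_0,c>0$, depending only on $d$ and $L$, such that the following holds for every primitive pointed substitution of depth $0$ and every $v$ with $\max|v|\le\lambda\le\lambda_0$.
\begin{enumerate}[(a)]
\item If $d\ge3$, then $\Sigma$ is an interval.
\item If $d=2$, then $\Sigma\supseteq[\min\Sigma+e^{-c/\lambda},\max\Sigma-e^{-c/\lambda}]$.
\end{enumerate}
\end{theorem}

By the Perron--Frobenius theorem, a periodic operator $H_U$ has a positive periodic solution at the energy $\max\sigma(H_U)$, unique up to a factor. We call it the \emph{ground state}. The next lemma is proved in Appendix~\ref{App:Ground}.

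\begin{lemma}\label{Lem:Ground}
Let $|v_0|,\dots,|v_n|\le\lambda$, and let $u$ be the ground state for $U(x)=v_{\min\{\nu(x),n\}}$. Put $\eta_n:=1$ if $d\ge3$ and $\eta_n:=n$ if $d=2$. There is a $C_1=C_1(d,L)$ such that $C_1\lambda\eta_n<1$ implies $\log(\max u/\min u)\le C_1\lambda\eta_n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{Thm:Weak}]
Take $V$ as in the proof of Theorem~\ref{Thm:Main}. Here $q_0=1$, so $V_m$ is a translate of $x\mapsto v_{\min\{\nu(x),m\}}$. Fix $\rho>1$ with $\rho^4<1+L^{-2}$, and choose $\lambda_0\le1$ so small that
\begin{equation}\label{Eq:Margin}
\tfrac12\lambda_0\rho^2\le\rho^{-2}(1+L^{-2})-\rho^2 .
\end{equation}
Let $n$ satisfy $C_1\lambda\eta_n\le\log\rho$. Then the ground states of $H_0,\dots,H_n$ obey $\max u\le\rho\min u$.

Let $E_m(k)$ be the largest eigenvalue of $H_m(k)$ and $E_m^*:=\max\sigma(H_m)$. With the ground state $u$ of $H_m$,
\[
E_m^*-E_m(k)=\min_\varphi\frac{\sum_{\{x,y\},\,x\sim y}u(x)u(y)|\varphi(x)-\varphi(y)|^2}{\sum_xu(x)^2|\varphi(x)|^2}.
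\]
Here $\varphi\neq0$ runs through the space of the fiber at $k$, and the sums are taken modulo $L^m\Z^d$. For $m\le n$ and $|k_i|\le\pi L^{-m}$, comparison with $u\equiv1$ gives
\begin{equation}\label{Eq:Compare}
\rho^{-2}\sum_i(2-2\cos k_i)\le E_m^*-E_m(k)\le\rho^2\sum_i(2-2\cos k_i).
\end{equation}
By reflection symmetry, $E_m$ is even in $k_1$. So each of its values on the hyperplane $k_1=\pi L^{-m-1}$ is a crossing energy. Put
\[
\beta_m:=2-2\cos(\pi L^{-m}),\qquad\alpha_m:=E_m^*-\rho^2\beta_{m+1}.
\]
On that hyperplane, let $k_2$ run from $0$ to $\pi L^{-m}$, with $k_3=\dots=k_d=0$. Then \eqref{Eq:Compare} and Lemma~\ref{Lem:Bloch} yield
\[
J_m:=\bigl[E_m^*-\rho^{-2}(\beta_m+\beta_{m+1}),\ \alpha_m\bigr]\subseteq\Sigma,\qquad m\le n .
\]

We show that consecutive intervals overlap. For $m\ge1$ we have $\beta_m\ge4L^{-2m}$ and $L^{-2}\beta_m\le\beta_{m+1}\le\beta_m/2$. Use the ground state of each of $H_{m-1},H_m$ as a trial function for the other. By \eqref{Eq:Vm},
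\[
|E_m^*-E_{m-1}^*|\le2\lambda\rho^2L^{-dm}\le\tfrac12\lambda\rho^2\beta_m,\qquad 1\le m\le n .
\]
With \eqref{Eq:Margin}, this shows that $\alpha_{m-1}$ is not smaller than the left endpoint of $J_m$. With $\lambda\le1$, it shows $\alpha_{m-1}\le\alpha_m$. Thus $[\alpha_0,\alpha_n]\subseteq\Sigma$. Since $H_0=\Delta+v_0$, the values of $E_0$ on $k_1=\pi/L$ fill the interval $v_0+2\cos(\pi/L)+[-2d+2,2d-2]$, which contains $[v_0,\alpha_0]$. Hence $[v_0,\alpha_n]\subseteq\Sigma$.

Replacing the value $v_n$ of $V_n$ on $W_n$ by $\lambda$ gives a potential that dominates $V$ and to which Lemma~\ref{Lem:Ground} applies. The same trial function argument gives $\max\Sigma\le E_n^*+2\lambda\rho^2L^{-dn}$. Therefore
\[
[v_0,\ \max\Sigma-CL^{-2n}]\subseteq\Sigma .
\]
Conjugation by $(-1)^{x_1+\dots+x_d}$ turns $H_V$ into $-H_{-V}$, so also $[\min\Sigma+CL^{-2n},v_0]\subseteq\Sigma$. If $d\ge3$ and $C_1\lambda_0\le\log\rho$, every $n$ is allowed and (a) follows. If $d=2$, take $n=\lfloor\log\rho/(C_1\lambda)\rfloor$ and decrease $\lambda_0$.
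\end{proof}

\subsection{Mirror holes}\label{Subsec:Mirror}
Let either $\ell(x)=x_1$, or let $d=L=2$ and $\ell(x)=x_1-x_2$. We call the latter the \emph{diagonal case}. For $c\in\Z$, the orthogonal reflection $R_c$ in the hyperplane $\{\ell=c\}$ is an automorphism of the graph $\Z^d$.

\begin{definition}\label{Def:MirrorHoles}
A bounded potential $V$ has \emph{mirror holes} if there are decreasing sets $W_n=\{x\mid\ell(x)\equiv c_n\bmod L^n\}$, $n\ge1$, such that the restriction of $V$ to $\Z^d\setminus W_n$ is invariant under $L^n\Z^d$ and under all $R_c$ with $c\equiv c_n\bmod L^n$. In the diagonal case, we also require that $V$ equals a constant $w$ off $W_1$.
\end{definition}

Let $\Sigma_n$ be the spectrum of the compression of $H_V$ to the strip $D_n:=\{c_n<\ell<c_n+L^n\}$. It depends on $c_n$ only modulo $L^n$.

\begin{theorem}\label{Thm:Mirror}
Let $V$ have mirror holes. Then $\Sigma_1\subseteq\Sigma_2\subseteq\dots\subseteq\sigma(H_V)$, and every $E\in\Sigma_n$ is the energy of a Bloch wave that vanishes on $W_n$. If $\bigcap_nW_n=\emptyset$, then
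\[
\sigma(H_V)=\overline{\textstyle\bigcup_n\Sigma_n}=\overline{\operatorname{int}\sigma(H_V)} .
\]
\end{theorem}

\begin{corollary}\label{Cor:Chair}
Let $S$ be a primitive mirrored substitution with arbitrary $v$, or the chair tiling substitution with $v(\mathtt y)=v(\mathtt g)$. Then $\Sigma$ is the closure of its interior. For the chair tiling, \eqref{Eq:ChairBands} holds.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{Thm:Mirror} with Lemma~\ref{Lem:Mirrored}, respectively with Lemma~\ref{Lem:Chair}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Mirror}]
The strip operator commutes with the translations in $L^n\Z^d\cap\ker\ell$. Its fibers are indexed by $k\in\ker\ell\subseteq\R^d$. They are given by the expression \eqref{Eq:Fiber} with truncated shifts, acting on the functions on $D_n$ that are invariant under these translations. Each $E\in\Sigma_n$ is an eigenvalue of some fiber, which gives a solution $\psi=e^{ik\cdot x}u$ on $D_n$.

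Extend $\psi$ by zero to $W_n$ and by odd reflection to the other strips. The eigenvalue equation holds on each strip by the symmetry of $V$. It holds on $W_n$ because $\psi$ and $\Delta\psi$ are both odd and so vanish there. The reflections preserve $k\cdot x$, so the extension of $u$ is $2L^n$-periodic. Hence $\psi$ is a Bloch wave and $E\in\sigma(H_V)$. Its restriction to $D_{n+1}$ is a nonzero bounded solution on that strip, so $E\in\Sigma_{n+1}$.

Next we show that no band of the strip is a single point, except possibly $\{w\}$ in the diagonal case. Suppose that $E$ is an eigenvalue for an open set of $k$. By analyticity of the determinant, it is then an eigenvalue for all complex $k$ with $\ell(k)=0$. If $\ell(x)=x_1$, this is impossible: $T_2$ is unitary, and we can let $e^{ik_2}\to\infty$. In the diagonal case put $A:=T_1+T_2$. For every $t>0$ there is a unit vector $u_t$ with
\[
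(tA+t^{-1}A^*+V-E)u_t=0 .
\]
A limit point $u$ of $u_t$ as $t\to\infty$ satisfies $Au=0$. Since $(A^*u)(x)=(Au)(x-e_1-e_2)$, also $A^*u=0$. Thus $\langle u,(V-E)u_t\rangle=0$, and so $\langle u,Vu\rangle=E$. The equations $Au=0$ on the lines $\ell=c_n+1,c_n+3,\dots$ show successively that $u$ vanishes on $\ell=c_n+2,c_n+4,\dots$ So $u$ is supported off $W_1$, and $E=w$.

Now let $\bigcap_n W_n=\emptyset$. Every cube lies in a single strip for large $n$, so $\bigcup_n\Sigma_n$ is dense in $\sigma(H_V)$ by Proposition~\ref{Prop:Standard}~(b). By the previous paragraph, $\sigma(H_V)$ differs from the closure of its interior by at most one point. That point would be isolated, which Proposition~\ref{Prop:Standard}~(c) excludes.
\end{proof}

\subsection{Transport}\label{Subsec:Transport}

\begin{proposition}\label{Prop:Transport}
Let $V$ be bounded, $m\ge1$, and let $O\subseteq\R^m$ be open. Suppose that $\psi_s=e^{ik(s)\cdot x}u_s$, $s\in O$, are Bloch waves of $H_V$ with a common period and with energies $E(s)$. Assume that $k$, $E$ and $u$ are smooth in $s$, that $k$ is an immersion, and that $\nabla E\ne0$. If $\varphi$ is finitely supported and $\langle\psi_{s_0},\varphi\rangle\ne0$ for some $s_0\in O$, then there is a $c>0$ such that
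\[
\sum_{|x|>ct}\bigl|(e^{-itH_V}\varphi)(x)\bigr|^2\ge c\,t^{m-d}\qquad\text{for all large }t .
\]
\end{proposition}

\begin{proof}
Near $s_0$ we may use $m$ of the coordinates of $k$ as parameters, say $s=(k_1,\dots,k_m)$. Write $x=(x',x'')\in\Z^m\times\Z^{d-m}$ and $\varphi_t:=e^{-itH_V}\varphi$. Choose a smooth $\chi$ with small support near $s_0$ such that
\[
\Psi_t:=\int\chi(s)e^{-itE(s)}\psi_s\,ds
\]
satisfies $c_0:=|\langle\Psi_0,\varphi\rangle|>0$. The operator $H_V$ is symmetric and bounded on $\ell^1$ and $\ell^\infty$, and $\Psi_t=e^{-itH_V}\Psi_0$. So $|\langle\Psi_t,\varphi_t\rangle|=c_0$ for all $t$. We split this pairing into three regions.

If $c$ is small, then $|\Psi_t(x)|\le Ct^{-d}$ for $|x|\le ct$ by non-stationary phase. This region contributes $o(1)$. If $B$ is large, the exponential series shows $\sum_{|x|>Bt}|\varphi_t(x)|\to0$. As $\Psi_t$ is uniformly bounded, this region also contributes $o(1)$.

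Fix $x''$ and the residue of $x$ modulo the period. Then $\Psi_t(x',x'')$ is a Fourier coefficient, indexed by $x'$, of a function of $s$ that is bounded uniformly in $t$ and $x''$. By Parseval's identity, $\sum_{x'}|\Psi_t(x',x'')|^2\le C$. The Cauchy--Schwarz inequality on $ct<|x|\le Bt$ now gives $c_0^2/2\le Ct^{d-m}\sum_{|x|>ct}|\varphi_t(x)|^2$ for large $t$.
\end{proof}

\begin{corollary}\label{Cor:Transport}
Let $p>0$ and $X_p(t):=\sum_x|x|^p|(e^{-itH_V}\varphi)(x)|^2$.
\begin{enumerate}[(a)]
\item If $V$ has mirror holes with empty intersection, then $\liminf_{t\to\infty}t^{1-p}X_p(t)>0$ for every finitely supported $\varphi\ne0$.
\item If $V$ has point holes with empty intersection, then $\liminf_{t\to\infty}t^{d-1-p}X_p(t)>0$ for $\varphi=\delta_y$ and all $y$ in some coset of a full-rank lattice.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Choose a strip $D_n$ containing $\supp\varphi$ and its neighbors. On an open set of $k$ of full measure, the fibers of the strip have locally analytic eigenvalues and orthonormal eigenbases. Suppose that $\varphi$ is orthogonal to all branches with non-constant energy. By the proof of Theorem~\ref{Thm:Mirror}, a branch with constant energy can only occur in the diagonal case and at energy $w$. So $\varphi$ would be an eigenfunction of the strip, and hence of $H_V$. But $H_V$ has no finitely supported eigenfunction, as one sees next to an extreme point of the support. Thus some non-constant branch is not orthogonal to $\varphi$. By analyticity, Proposition~\ref{Prop:Transport} applies to its odd extension, with $m=d-1$.

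(b) By Lemma~\ref{Lem:Few}~(a) the set $\Cc$ is uncountable, so some $\Cc_n$ contains an interval. Consider the triples $(E,e^{ik},u)$, with $u$ being $q_{n+1}$-periodic, that describe Bloch waves of $H_n$ vanishing on $W_{n+1}$. They form a semialgebraic set, whose projection to the $E$-axis contains that interval by Lemma~\ref{Lem:Bloch}. Such a projection has a semialgebraic section, which is smooth outside a finite set \cite{BCR98}. Along it, $k$ is not constant on any interval, because each fiber has finite spectrum. Proposition~\ref{Prop:Transport} applies on a subinterval, with $m=1$ and any $y$ at which $u$ does not vanish.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Labels via Fermi surfaces}\label{Sec:Labels}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now construct the integers used in Lemma~\ref{Lem:Few}. This is the step that fails for $d=1$.

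\begin{proposition}\label{Prop:Labels}
Let $V$ have point holes. To every $E$ that is not a crossing energy of level $m$, one can assign an integer $g_m(E)$ such that the following holds.
\begin{enumerate}[(a)]
\item We have $g_m(E)=M_m(k,E)$ for some $k\notin\Phi_m(E)$.
\item If $E$ is not a crossing energy of level $m+1$ either, then
\[
g_{m+1}(E)-L^dg_m(E)\in\{0,\operatorname{sign}(v_m-v_{m+1})\}.
\]
\end{enumerate}
\end{proposition}

Let $\T^2:=\R^2/\Z^2$. A loop in $\T^2$ is \emph{essential} if its class in $H_1(\T^2;\Z)=\Z^2$ is nonzero. By a \emph{graph} we mean the zero set of a nonzero real trigonometric polynomial on $\T^2$. Finite unions and translates of graphs are graphs. Every graph is a subcomplex of dimension at most one in a triangulation of $\T^2$ \cite{BCR98}. A graph is \emph{inessential} if it contains no essential loop.

\begin{lemma}\label{Lem:Chord}
Let $X\subseteq\T^2$ be a graph with $X\cap(X+\theta)=\emptyset$ for all nonzero $\theta\in(L^{-1}\Z/\Z)^2$. Then $X$ is inessential.
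\end{lemma}

\begin{proof}
Simple cycles generate the first homology of a graph. So if $X$ contains an essential loop, it contains an essential simple closed curve. The class $p\in\Z^2$ of such a curve is a primitive vector, and so $p/L\notin\Z^2$.

Let $\Gamma\subseteq\R^2$ be a connected lift of the curve. It satisfies $\Gamma+p=\Gamma$. The linear function $h(x):=\det(p,x)$ attains a minimum $h_-$ and a maximum $h_+$ on $\Gamma$, and $\Gamma$ joins the two ends of the strip $\{h_-\le h\le h_+\}$. Therefore $\Gamma$ meets every path in this strip from the line $\{h=h_-\}$ to the line $\{h=h_+\}$. Since $h(p)=0$, the translate $\Gamma+p/L$ contains such a path. Hence $X$ meets $X+p/L$, a contradiction.
\end{proof}

\begin{lemma}\label{Lem:Sea}
Let $X\subseteq\T^2$ be an inessential graph. Then exactly one component $U(X)$ of $\T^2\setminus X$ contains an essential loop, and every essential loop in $\T^2$ meets $U(X)$. If $X'\subseteq X$ is a graph, then $U(X)\subseteq U(X')$.
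\end{lemma}

\begin{proof}
Poincar\'e--Lefschetz duality identifies the image of $H_1(\T^2\setminus X;\Q)$ in $H_1(\T^2;\Q)$ with the kernel of the restriction $H^1(\T^2;\Q)\to H^1(X;\Q)$. This restriction is zero because $X$ is inessential. So $\T^2\setminus X$ contains two loops with linearly independent classes. Any two loops in $\T^2$ with independent classes intersect. Hence these two lie in one component, and every essential loop meets at least one of them. Uniqueness and the last claim follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Labels}]
Rescale the momenta so that $\frac{2\pi}{q_m}\Z^d$ becomes $\Z^d$. Then $\Theta_m=(L^{-1}\Z/\Z)^d$. For $y\in\R^{d-2}$ consider the section
\[
X_y:=\{\xi\in\T^2\mid(\xi,y)\in\Phi_m(E)\}.
\]
For $d=2$ there is just one section. Each $X_y$ is a graph by (F3), and it is inessential by Lemma~\ref{Lem:Chord}. The function $M_m(\cdot,E)$ is locally constant off the closed set $\Phi_m(E)$. So it takes a single value $g(y)$ on $U(X_y)\times\{y\}$.

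Fix an essential loop in $U(X_y)$. By compactness, it avoids $X_{y'}$ for all $y'$ in a ball around $y$, and it then lies in $U(X_{y'})$. Hence $g(y')=g(y)$ on this ball. So $g$ is constant on $\R^{d-2}$. We define $g_m(E)$ to be its value, and (a) holds.

For (b), put
\[
Y_\theta:=\{\xi\in\T^2\mid(\xi,0)+\theta\in\Phi_m(E)\},\qquad Y:=\bigcup_{\theta\in\Theta_m}Y_\theta .
\]
Each $Y_\theta$ is a translate of a section, so it is an inessential graph. The sets $Y_\theta$ are pairwise disjoint, because $E$ is not a crossing energy of level $m$. A loop in $Y$ thus lies in a single $Y_\theta$, and $Y$ is inessential. Since $U(Y)\subseteq U(Y_\theta)$ for every $\theta$,
\begin{equation}\label{Eq:Fold}
\sum_{\theta\in\Theta_m}M_m\bigl((\xi,0)+\theta,E\bigr)=L^dg_m(E)\qquad\text{for all }\xi\in U(Y).
\end{equation}

In the present scaling, the sections of level $m+1$ lie in the torus $\R^2/L^{-1}\Z^2$. By construction, this torus contains an essential loop along which $M_{m+1}((\xi,0),E)=g_{m+1}(E)$. Traversed $L$ times, the loop lifts to an essential loop in $\T^2$. By Lemma~\ref{Lem:Sea}, the lift meets $U(Y)$ at some point $\xi$. Put $k:=(\xi,0)$.

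Regard $H_m$ as a $q_{m+1}$-periodic operator. Its fiber at $k$ is then $\bigoplus_{\theta\in\Theta_m}H_m(k+\theta)$, which has $L^dg_m(E)$ eigenvalues below $E$ by \eqref{Eq:Fold}. By \eqref{Eq:Vm}, we obtain $H_{m+1}(k)$ from it by adding $v_{m+1}-v_m$ times a projection of rank one. This changes the number of eigenvalues below $E$ by $0$ or by $\operatorname{sign}(v_m-v_{m+1})$. The resulting number is $g_{m+1}(E)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two classes of substitutions}\label{Sec:Classes}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

It remains to locate the holes. In this section $S$ is primitive. For digits $f_0,\dots,f_{n-1}\in F$, $y\in\Z^d$ and any configuration $\omega_0$,
\begin{equation}\label{Eq:Digits}
S^n(\omega_0)\Bigl(\sum_{i<n}L^if_i+L^ny\Bigr)=\pi_{f_0}\circ\dots\circ\pi_{f_{n-1}}\bigl(\omega_0(y)\bigr).
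\end{equation}

\begin{lemma}\label{Lem:Desub}
For every $\omega\in\Omega(S)$ there are digits $t_0,t_1,\ldots\in F$ and $\omega_1,\omega_2,\ldots\in\Omega(S)$ such that
\[
\omega=S^n(\omega_n)(\,\cdot+\tau_n),\qquad\tau_n:=\sum_{i<n}L^it_i,\qquad n\in\N .
\]
Every sequence of digits occurs for some $\omega\in\Omega(S)$.
\end{lemma}

\begin{proof}
Each large cube of $\omega$ occurs in some $S(S^n(a))$. By compactness, $\omega=S(\omega_1)(\cdot+t_0)$ for some $\omega_1\in\Omega(S)$ and $t_0\in F$. Iterating gives the first claim. For given digits, the sets $\{S^n(\omega')(\cdot+\tau_n)\mid\omega'\in\Omega(S)\}$ are nonempty, compact and decreasing, which gives the second.
\end{proof}

\subsection{Pointed substitutions}

\begin{lemma}\label{Lem:Pointed}
Let $S$ be pointed of depth $j$. There is an $\omega\in\Omega(S)$ such that $V=v\circ\omega$ has point holes with $q_0=L^j$ and $\bigcap_mW_m=\emptyset$. Moreover, there is a $\kappa>j$, depending only on $S$, such that the following holds for all $m\in\N_0$, $n=m+j+1$ and $\omega_0\in\Aa^{\Z^d}$.
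\begin{enumerate}[(a)]
\item A translate of $v\circ S^n(\omega_0)$ agrees with $V$ off $W_{m+1}$.
\item If $n\ge\kappa$, every patch of $v\circ S^n(\omega_0)$ on a cube of side $L^{n-\kappa}$ occurs in $V_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_n$ be the coset of $L^n\Z^d$ whose first $n$ digits all equal $f_*$. If $i<n$ and $x\in Z_i\setminus Z_{i+1}$ has $i$-th digit $f$, then by \eqref{Eq:Digits} the letter $S^n(\omega_0)(x)$ is the value of the constant map $\pi_{f_*}^i\circ\pi_f$. It is independent of $\omega_0$, and for $i\ge j$ also of $f$. For $\omega$ as in Lemma~\ref{Lem:Desub}, the sets $W_m:=Z_{m+j}-\tau_{m+j}$ are therefore point holes of $v\circ\omega$, and (a) holds. A given site lies in all $W_m$ for only one digit sequence. So all but countably many digit sequences give $\bigcap_m W_m=\emptyset$.

A cube of side at most $L^n$ meets $Z_n$ in at most one site, where $S^n(\omega_0)$ has the letter $\pi_{f_*}^n(a)$ for some $a$. The letter $a$ occurs in every $\omega'\in\Omega(S)$. Hence the patch of $S^n(\omega_0)$ on this cube occurs in $S^n(\omega')\in\Omega(S)$.

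By Lemma~\ref{Lem:Desub}, a patch of side $L^i$ in an element of $\Omega(S)$ occurs in $S^i(P)$, where $P$ is a patch of side $2$ in an element of $\Omega(S)$. By primitivity, there is a $\kappa>j$ such that all these $P$ occur in $S^{\kappa-1}(a)$ for every $a$. Taking $i=n-\kappa$, we see that the patches in (b) occur in $v\circ S^{n-1}(a)$ for every $a$. Finally, $\omega$ contains a block $S^{n-1}(a)$ disjoint from $W_{m+1}$, and $V=V_m$ on it.
\end{proof}

\subsection{Mirrored substitutions}

\begin{definition}\label{Def:Mirrored}
A block substitution is \emph{mirrored} if, for all $0<i<L$ and all $f'\in\{0,\dots,L-1\}^{d-1}$, the map $\pi_{(i,f')}$ is constant and equal to $\pi_{(L-i,f')}$.
\end{definition}

\begin{example}
The period doubling substitution is mirrored. For $L=2$, the definition only asks that the right half of $S_0(a)$ does not depend on $a$. The left half is an arbitrary substitution rule on $\Z^{d-1}$. Another example is the three-letter substitution with $\pi_{(0,0)}=\mathrm{id}$ and three distinct constant column maps. It records whether the $2$-adic valuation of $x_1$ is smaller than, equal to, or larger than that of $x_2$.
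\end{example}

\begin{lemma}\label{Lem:Mirrored}
If $S$ is mirrored, then $v\circ\omega$ has mirror holes with $\ell(x)=x_1$ for every $\omega\in\Omega(S)$. For some $\omega$, their intersection is empty.
\end{lemma}

\begin{proof}
Let $x_1\not\equiv0\bmod L^n$, and let $m<n$ be the position of the first nonzero digit of $x_1$. By \eqref{Eq:Digits}, the letter $S^n(\omega_0)(x)$ depends only on the digits $f_0,\dots,f_m$ of $x$. A reflection $R_c$ with $c\in L^n\Z$ fixes $f_0,\dots,f_{m-1}$ and replaces $f_m=(i,f')$ by $(L-i,f')$. So it preserves the letter. Hence $W_n:=\{x\mid\ell(x+\tau_n)\equiv0\bmod L^n\}$ are mirror holes. Among the uncountably many digit sequences with all $t_i\in\Z e_1$, only countably many give $\bigcap_nW_n\ne\emptyset$.
\end{proof}

\begin{thebibliography}{BBPT26}

\bibitem[BBPT26]{BBPT26} R.~Band, S.~Beckus, F.~Pogorzelski and L.~Tenenbaum, \emph{Spectral pollution in substitution systems}, arXiv:2604.12637.

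\bibitem[Bec26]{Bec26} S.~Beckus, \emph{The butterflies' effects}, Habilitation thesis, Universit\"at Potsdam, arXiv:2605.27150.

\bibitem[BT25]{BT25} S.~Beckus and A.~Takase, \emph{Spectral estimates of dynamically-defined and amenable operator families}, J. Spectr. Theory 15 (2025), 563--610.

\bibitem[BCR98]{BCR98} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BG95]{BG95} A.~Bovier and J.-M.~Ghez, \emph{Remarks on the spectral properties of tight-binding and Kronig--Penney models with substitution sequences}, J. Phys. A 28 (1995).

\bibitem[CKS87]{CKS87} E.~Carlen, S.~Kusuoka and D.~Stroock, \emph{Upper bounds for symmetric Markov transition functions}, Ann. Inst. H. Poincar\'e Probab. Statist. 23 (1987).

\bibitem[DG11]{DG11} D.~Damanik and A.~Gorodetski, \emph{Spectral and quantum dynamical properties of the weakly coupled Fibonacci Hamiltonian}, Comm. Math. Phys. 305 (2011).

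\bibitem[Del99]{Del99} T.~Delmotte, \emph{Parabolic Harnack inequality and estimates of Markov chains on graphs}, Rev. Mat. Iberoamericana 15 (1999).

\bibitem[ES17]{ES17} A.~Elgart and S.~Sodin, \emph{The trimmed Anderson model at strong disorder: localisation and its breakup}, J. Spectr. Theory 7 (2017).

\bibitem[GHM80]{GHM80} A.~Grossmann, R.~H{\o}egh-Krohn and M.~Mebkhout, \emph{The one particle theory of periodic point interactions}, Comm. Math. Phys. 77 (1980).

\bibitem[HKK24]{HKK24} P.~D.~Hislop, W.~Kirsch and M.~Krishna, \emph{Eigenfunctions and quantum transport with applications to trimmed Schr\"odinger operators}, arXiv:2401.07262.

\bibitem[Hop37]{Hop37} H.~Hopf, \emph{\"Uber die Sehnen ebener Kontinuen und die Schleifen geschlossener Wege}, Comment. Math. Helv. 9 (1937).

\bibitem[KL13]{KL13} Y.~Karpeshina and Y.-R.~Lee, \emph{Spectral properties of a limit-periodic Schr\"odinger operator in dimension two}, J. Anal. Math. 120 (2013).

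\bibitem[KK20]{KK20} W.~Kirsch and M.~Krishna, \emph{Quantum lattice wave guides with randomness -- localisation and delocalisation}, arXiv:2006.13686.

\bibitem[Len02]{Len02} D.~Lenz, \emph{Singular spectrum of Lebesgue measure zero for one-dimensional quasicrystals}, Comm. Math. Phys. 227 (2002).

\bibitem[LTWW02]{LTWW02} Q.-H.~Liu, B.~Tan, Z.-X.~Wen and J.~Wu, \emph{Measure zero spectrum of a class of Schr\"odinger operators}, J. Stat. Phys. 106 (2002).

\bibitem[Tak16]{Tak16} Y.~Takahashi, \emph{Quantum and spectral properties of the Labyrinth model}, J. Math. Phys. 57 (2016).

\end{thebibliography}

\appendix

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Chair tiling}\label{App:Chair}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

With the origin in the lower left corner, the rule of Section~\ref{Subsec:Chair} has the column maps
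\[
\begin{array}{c|cccc}
 &\mathtt r&\mathtt b&\mathtt y&\mathtt g\\\hline
\pi_{(0,0)}&\mathtt r&\mathtt b&\mathtt r&\mathtt r\\
\pi_{(1,1)}&\mathtt r&\mathtt b&\mathtt b&\mathtt b\\
\pi_{(0,1)}&\mathtt y&\mathtt y&\mathtt y&\mathtt g\\
\pi_{(1,0)}&\mathtt g&\mathtt g&\mathtt y&\mathtt g
\end{array}
\]

\begin{lemma}\label{Lem:Chair}
Let $S$ be the chair tiling substitution and $v(\mathtt y)=v(\mathtt g)=w$. For every $\omega\in\Omega(S)$, the potential $v\circ\omega$ has mirror holes with $\ell(x)=x_1-x_2$. For some $\omega$, their intersection is empty. The set in \eqref{Eq:ChairBands} is contained in $\Sigma_2$.
\end{lemma}

\begin{proof}
Let $\ell(x)$ be an odd multiple of $2^m$, with $m<n$. Then the digits $f_0,\dots,f_{m-1}$ of $x$ lie in $\{(0,0),(1,1)\}$, and $f_m\in\{(0,1),(1,0)\}$. The map $\pi_{f_m}$ takes values in $\{\mathtt y,\mathtt g\}$. By \eqref{Eq:Digits} and the table,
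\begin{equation}\label{Eq:ChairPot}
v\bigl(S^n(\omega_0)(x)\bigr)=
\begin{cases}
w,&m=0,\\
v(\mathtt r),&m\ge1,\ f_{m-1}=(0,0),\\
v(\mathtt b),&m\ge1,\ f_{m-1}=(1,1).
\end{cases}
\end{equation}
This depends only on $x$ modulo $2^n$ and is symmetric in $x_1,x_2$. For $c\in2^n\Z$, the reflection $R_c(x)=(x_2+c,x_1-c)$ swaps the coordinates modulo $2^n$. The first two claims now follow as in Lemma~\ref{Lem:Mirrored}.

The strip $D_1$ is a single diagonal and contains no edges, so $\Sigma_1=\{w\}\subseteq\Sigma_2$. Let $E\ne w$. Up to translation, $D_2$ consists of the diagonals $\ell=1,2,3$. The potential equals $w$ on the outer two. On the middle one, its values $w_i$ at $(i+2,i)$ alternate between $v(\mathtt r)$ and $v(\mathtt b)$. Put $\phi_i:=\psi(i+2,i)$. Eliminating the outer diagonals from the eigenvalue equation gives
\[
2(\phi_{i-1}+\phi_{i+1})=A_i\phi_i,\qquad A_i:=(E-w)(E-w_i)-4 .
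\]
The transfer matrix over one period has trace $A_0A_1/4-2$. So a nonzero bounded solution exists exactly when $0\le A_0A_1\le16$.
\end{proof}

Suppose that $v(\mathtt r)\ne v(\mathtt b)$. By \eqref{Eq:ChairPot}, the potential has minimal period $2^m$ along the diagonals belonging to $m$. A period $t$ of the potential must preserve these families of diagonals, which forces $\ell(t)=0$. It must also preserve the pattern on each of them, which forces $t=0$. So the potential is aperiodic. It is not of the form $V_1(x_1)+V_2(x_2)$, because such a function is $2$-periodic once it is constant on one class of the checkerboard.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Ground states}\label{App:Ground}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For $u:\Z^d\to(0,\infty)$ with $\sup u\le3\inf u$, let
\[
(\Ll\phi)(x):=u(x)^{-2}\sum_{y\sim x}u(x)u(y)\bigl(\phi(x)-\phi(y)\bigr).
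\]
We use the standard upper bound for uniformly elliptic random walks \cite{CKS87,Del99} in the following form. The kernel of $e^{-s\Ll}$ satisfies
\begin{equation}\label{Eq:Heat}
p_s(x,y)\le C(1+s)^{-d/2}\exp\Bigl(-\frac{c|x-y|}{\sqrt{1+s}}\Bigr),\qquad s\ge0,\quad x,y\in\Z^d,
\end{equation}
with constants depending only on $d$. Below, $|\cdot|$ is the maximum norm, and constants depend only on $d$ and $L$.

\begin{proof}[Proof of Lemma~\ref{Lem:Ground}]
After subtracting a constant and doubling $\lambda$, we may assume $v_n=0$. Then $U=\sum_{m<n}v_m\mathbf 1_{B_m}$ with $B_m:=\{\nu=m\}$. Start from the zero potential and switch on these terms one after the other, for $m=0,\dots,n-1$, each linearly in a parameter $t\in[0,1]$. During step $m$ the potential is $q$-periodic with $q:=L^{m+1}$, and the normalized ground state $u$ is smooth in $t$. We estimate $\phi:=\partial_t\log u$ for as long as $\log(\max u/\min u)\le1$.

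Let $\langle\cdot\rangle$ be the mean over a period with weight $u^2$. Differentiating the eigenvalue equation gives $\Ll\phi=v_m(\mathbf 1_{B_m}-\langle\mathbf 1_{B_m}\rangle)$. Hence
\[
\phi-\langle\phi\rangle=v_m\int_0^\infty e^{-s\Ll}\bigl(\mathbf 1_{B_m}-\langle\mathbf 1_{B_m}\rangle\bigr)\,ds .
\]
Fix $x$ and put $r_m:=\dist(x,B_m)\le L^m$. Since $B_m\subseteq L^m\Z^d$, we have $\langle\mathbf 1_{B_m}\rangle\le Cq^{-d}$, and \eqref{Eq:Heat} gives
\[
e^{-s\Ll}\mathbf 1_{B_m}(x)\le C(1+s)^{-d/2}\exp\Bigl(-\frac{c\,r_m}{2\sqrt{1+s}}\Bigr),\qquad s\le q^2 .
\]
On $q$-periodic functions, $\Ll$ has spectral gap at least $cq^{-2}$, by comparison with $u\equiv1$. By \eqref{Eq:Heat}, the periodized kernel at time $q^2$ is at most $Cq^{-d}$. So for $s\ge q^2$ the integrand is bounded by $Cq^{-d}e^{-cs/q^2}$. Integrating in $s$, we obtain
\[
|\phi(x)-\langle\phi\rangle|\le C\lambda G_m,\qquad
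G_m:=\begin{cases}(1+r_m)^{2-d},&d\ge3,\\[2pt] 1+\log\dfrac{L^{m+1}}{1+r_m},&d=2.\end{cases}
\]

It remains to sum over $m$. For $m<m'$, the sets $B_m$ and $B_{m'}$ are disjoint subsets of $L^m\Z^d$, so $r_m+r_{m'}\ge L^m$. Thus, for each $i\ge0$, at most one index $m\ge i$ has $r_m<L^i/2$, and at most $i+1$ indices do so in total. The increasing rearrangement $r_0^*\le\dots\le r_{n-1}^*$ therefore satisfies $1+r_i^*\ge L^{i-1}/2$. This gives $\sum_{m<n}G_m\le C\eta_n$, uniformly in $x$.

The terms $\langle\phi\rangle$ do not depend on $x$. Integrating along the path, we conclude that $\log(\max u/\min u)\le C_1\lambda\eta_n$ for as long as the left-hand side is at most $1$. It starts at $0$ and varies continuously. So if $C_1\lambda\eta_n<1$, the bound holds along the whole path.
\end{proof}

\end{document}
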